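# The Brill–Noether existence theorem for vector bundles in large genus, and Butler's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k>r\ge1$. We prove that a general curve of sufficiently large genus carries a stable bundle of rank $r$ and degree $d$ generated by $k$ sections whenever the Brill–Noether number is non-negative. The bundle can be chosen with stable kernel bundle and injective Petri map, so Butler's conjecture holds on a component of the expected dimension. We also give explicit, slightly weaker existence results. Finally, we show that Butler's conjecture as stated is false in every composite genus.

## 1. Introduction

We work over $\mathbb C$. Let $k>r\ge 1$ and $m=k-r$. A *generated coherent system* of type $(r,d,k)$ on a smooth projective curve $C$ of genus $g$ is a bundle $E$ of rank $r$ and degree $d$ with a $k$-dimensional subspace $V\subset H^0(E)$ generating it. Its *kernel bundle* $M$ is defined by
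$$0\to M\to V\otimes\mathcal O_C\to E\to 0 .$$
Brivio, Fallucca and Favale [BFF] construct stable bundles in higher dimension from such sequences with $r=1$, deducing stability from the case of curves. The underlying question is for which invariants such a sequence exists with $E$ and $M$ stable. For $r,m\geq2$ this is open already on curves, where it combines the existence problem of higher rank Brill–Noether theory with Butler's conjecture.

The expected number of moduli of $(E,V)$ is
$$\beta=\beta(g,d)=r^2(g-1)+1-k\bigl(k-d+r(g-1)\bigr)=kd-rm(g-1)-(k^2-1).$$
Let $B(r,d,k)$ be the locus of stable bundles with $h^0\ge k$. Let $S_0(r,d,k)$ be the moduli space of generated systems that are $\alpha$-stable for small $\alpha>0$. For a generated system,
$$E\text{ stable}\ \Rightarrow\ (E,V)\in S_0\ \Rightarrow\ E\text{ semistable}.$$
The space $S_0$ is smooth of dimension $\beta$ at $(E,V)$ if and only if the Petri map $V\otimes H^0(E^\vee\otimes K)\to H^0(E\otimes E^\vee\otimes K)$ is injective. The same holds for $B(r,d,k)$ when $V=H^0(E)$; see [Ne, §1].

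**Butler's conjecture** [Bu, Conjecture 2]. *On a general curve of genus $g\geq3$, every $(E,V)$ in a dense open subset of $S_0(r,d,k)$ has $(M^\vee,V^*)\in S_0(m,d,k)$, and the two spaces are birational.*

Call a generated system **good** if $E$ and $M$ are stable and the Petri map is injective. The kernel of the Petri map is dual to $H^1(M^\vee\otimes E)$, so $(M^\vee,V^*)$ is then good too. A good system therefore gives birational, generically smooth components of $S_0(r,d,k)$ and $S_0(m,d,k)$ of dimension $\beta$. In particular, it can exist only if $\beta\ge0$.

### Previous results

* For $r=1$ and $g\ge3$, good systems exist on a general curve whenever $\beta\geq 0$. This combines classical Brill–Noether theory [ACGH] with the stability theorem of Farkas–Larson [FL]; semistability is due to Bhosle–Brambila-Paz–Newstead [BBN]. The case $m=1$ is dual [BN].
* In higher rank, $\beta\ge0$ does not always imply $B(r,d,k)\neq\emptyset$. The best general existence theorems are those of Teixidor i Bigas [Te] and Mercat [Me], extended in [BMNO]; see [Ne, §§2–3], and [BN] for further examples. For fixed $(r,k)$ these theorems require $d\ge (1-1/\lceil k/r\rceil)\,rg+O(1)$, whereas $\beta\ge0$ means $d\ge(1-r/k)\,rg+O(1)$. Unless $r\mid k$, the gap is linear in $g$. For $(r,k)=(2,5)$ the two thresholds are $4g/3$ and $6g/5$.
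* Lian [Li] proved a sharp existence theorem for unobstructed maps from general curves to quadrics, a class of targets that includes $\mathrm{Gr}(2,4)$.
* Feyzbakhsh–Novik–Ortega [FNO] proved that the general kernel bundle is stable when $g\ge8$ and $d>r(2g-2)$. Some rank two cases with four or five sections are also known; see [BMGNO] and the references in [FNO], where Butler's conjecture is recorded as open in general.

### New results

**Theorem A.** *Fix $k>r\ge1$. There is $g_0=g_0(r,k)$ such that the following hold for all $g\ge g_0$ and all $d$ with $\beta(g,d)\ge0$.*

1. *A general curve of genus $g$ carries a good system of type $(r,d,k)$.*
2. *Every smooth curve of genus $g$ carries a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$.*
3. *If $k\ge d-r(g-1)$, then on a general curve $B(r,d,k)$ has a generically smooth component of dimension $\beta$.*

We do not estimate $g_0$. The next theorem is explicit, at the cost of an error independent of $g$. Put
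$$\mu_{BN}(\lambda)=\lambda+(g-1)(1-1/\lambda),$$
so that $\beta=1+kr\bigl(d/r-\mu_{BN}(k/r)\bigr)$.

**Theorem B.** *Let $C$ be a general curve of genus $g\ge2$.*

1. *If $r,m\ge2$ and $\beta>krm$, then $C$ carries a good system of type $(r,d,k)$.*
2. *Let $\lambda>1$ and $\mu\ge\mu_{BN}(\lambda)+2$ be rational. Suppose $g-1\ge q(q-1)$, where $q=\lceil\lambda^2/(\lambda-1)\rceil$. Then $C$ carries a good system of type $(r,r\mu,r\lambda)$ for all large $r$ with $r\mu,r\lambda\in\mathbb Z$.*

Theorem A(1) needs a hypothesis on the genus, and it cannot be extended to all components.

**Theorem C.** *Butler's conjecture is false in every composite genus. More precisely, let $C$ be a general curve of genus $g$.*

1. *If $g=4$, then $S_0(3,11,6)$ is non-empty, with $\beta=4$, and none of its members has semistable kernel bundle.*
2. *If $g=ab$ with $a\ge3$ and $b\ge2$, put $\ell=(a-1)(b+1)$. Then $S_0(2a-2,2\ell+1,2a)$ has a non-empty open subset on which the kernel bundle is not semistable.*

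**Method.** We smooth unobstructed maps from nodal curves to a Grassmannian, as [FL] do for projective space. Identifying two points with the same image raises the genus by one and lowers $\beta$ by $rm$. The difficulty is to make these conditions independent all the way down to $\beta=0$. The new ingredient is Proposition 3.3. It shows that, by attaching rational curves which leave the space of first-order deformations unchanged, we can create points at which the non-trivial deformations take general values.

## 2. Maps to the Grassmannian

Let $G$ be the Grassmannian of rank $r$ quotients of $V=\mathbb C^k$. It has tautological sequence $0\to\mathcal S\to V\otimes\mathcal O\to\mathcal Q\to0$ and tangent bundle $T=\mathcal S^\vee\otimes\mathcal Q$. We use three classical facts: $\operatorname{Pic}G=\mathbb Z$; $H^0(G,T)=\mathfrak g:=\operatorname{End}(V)/\mathbb C$; and $T$ is slope stable [Ra, Um].

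Let $f:X\to G$ be a map from a connected projective nodal curve of arithmetic genus $g$. Write $E=f^*\mathcal Q$, $M=f^*\mathcal S$ and $d=\deg E$. Then
$$\chi(f^*T)=\beta(g,d)+\dim\mathfrak g. \tag{1}$$
Call $f$ **admissible** if

* $d>0$ and $H^1(X,f^*T)=0$;
* $E$ and $M$ are semistable on every component of the normalization of $X$, and both are stable on some component.

In this case $V\to H^0(E)$ is injective, because $M$ has no sections on a component of positive degree. The following smoothing argument is standard.

**Lemma 2.1.** *Suppose there is an admissible map $f$ of genus $g\ge2$ and degree $d$. Then a general curve of genus $g$ carries a good system $(E',V)$ of type $(r,d,k)$ with $h^0(E')\le h^0(X,f^*\mathcal Q)$.*

*Proof.* Since $H^1(f^*T)=0$, the map extends over a smoothing of $X$, after an étale base change. We show that $E$ is stable on the geometric generic fibre. The proof for $M$ is the same.

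Take a subbundle of rank $s$ and degree $e$ on that fibre, with $0<s<r$. After base change, properness of the Quot scheme gives a limit $N_0\subset E$ on $X$. It has rank $s$ on each component, and $\chi(N_0)=e+s(1-g)$.

Let $\nu$ be the normalization map and $N\subset\nu^*E$ the subbundle generically equal to $N_0$. At a node with branches $p,p'$, the subsheaf $E\cap\nu_*N$ of $\nu_*N$ has colength $\dim(N_p+N_{p'})\ge s$. Hence $\chi(N_0)\le\deg N+s(1-g)$. Therefore $e\le \deg N<sd/r$, by admissibility.

So a general smooth fibre carries a good system. Since $H^1(M^\vee\otimes E)=0$, this system deforms to all nearby curves. Openness of stability and semicontinuity finish the proof. ∎

Suppose a smooth curve $Y$ is attached to $X$ along a set $D$ of smooth points, and $f$ is defined on $X\cup Y$. There is an exact sequence
$$0\to f^*T|_Y(-D)\to f^*T\to f^*T|_X\to0 .\tag{2}$$
Thus admissibility is preserved if $E|_Y$ and $M|_Y$ are semistable and $H^1(f^*T|_Y(-D))=0$. We attach two kinds of curves.

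**Lemma 2.2.** *Let $Y$ be an elliptic curve and $e\ge k$. There is a map $f:Y\to G$ of degree $e$ with $E$ and $M$ semistable. For such a map, $f^*T$ is semistable of slope $ke/rm\ge4$.*

*Proof.* A semistable bundle $E$ of rank $r$ and degree $e>r$ is globally generated and has $h^0=e$. Since $r+1\le k\le e$, a general $k$-dimensional space of sections generates it. Then $H^0(M)=0$, so $H^1(M^\vee)=0$.

Deform $M^\vee$ to a semistable bundle. The surjection $V^*\otimes\mathcal O\to M^\vee$ deforms with it, and $E$ remains semistable by openness. Finally, tensor products of semistable bundles are semistable. ∎

Call $u:\mathbb P^1\to G$ **balanced** if $u^*\mathcal Q\cong\mathcal O(m)^{r}$ and $u^*\mathcal S\cong\mathcal O(-r)^m$. Such a curve has degree $rm$, and $u^*T\cong\mathcal O(k)^{rm}$.

Balanced curves exist. Take $V=\operatorname{Sym}^{k-1}\mathbb C^2$ and send $[l]$ to the subspace $l^r\operatorname{Sym}^{m-1}\mathbb C^2$. Its annihilator under the $\mathrm{SL}_2$-invariant pairing is $l^m\operatorname{Sym}^{r-1}\mathbb C^2$, which gives both splitting types.

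Balanced curves form an open subset $\mathcal B\subset\operatorname{Mor}(\mathbb P^1,G)$. Fix distinct points $t_0,\dots,t_k\in\mathbb A^1$. Since $\mathcal O(-1)$ has no cohomology, the evaluation map
$$\mathrm{ev}:\mathcal B\to G^{k+1},\qquad u\mapsto(u(t_0),\dots,u(t_k))$$
is étale. By homogeneity of $G$ we obtain:

$(*)$ *For any $x_0\in G$ and general $x_1,\dots,x_k\in G$, some balanced curve satisfies $u(t_i)=x_i$ for all $i$.*

## 3. Interpolation hulls

Let $\Lambda$ be a finite-dimensional vector space, and let $\pi:Z\to G$ be the total space of $\Lambda^*\otimes T$. Thus $Z_x=\operatorname{Hom}(\Lambda,T_x)$, and $Z=G$ if $\Lambda=0$.

A *balanced curve in $Z$* is a lift of some $u\in\mathcal B$, that is, a section of $u^*(\Lambda^*\otimes T)\cong\mathcal O(k)^n$, where $n=rm\dim\Lambda$. Each $u$ has a unique lift with arbitrarily prescribed values over $t_0,\dots,t_k$. So evaluation at these points is again an étale map, from the space of balanced curves in $Z$ to $Z^{k+1}$.

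Call a subset $R\subset Z$ **full** if it contains every balanced curve whose values at $t_0,\dots,t_k$ lie in $R$. The **hull** $\langle S\rangle$ is the smallest full set containing $S$. An irreducible closed set $W$ is *generically in $R$* if $R$ contains a dense open subset of $W$.

**Lemma 3.1.** *Let $R$ be full, let $W$ be generically in $R$, and let $z\in R$. Suppose some balanced curve has $u(t_0)=z$ and $u(t_1),\dots,u(t_k)\in W$. Then some irreducible closed set $W'\supset W\cup\{z\}$ is generically in $R$.*

*Proof.* Let $W^\circ\subset R$ be dense and open in $W$. The scheme $\mathrm{ev}^{-1}(\{z\}\times W^k)$ is non-empty and étale over $W^k$. Hence $\mathrm{ev}^{-1}(\{z\}\times (W^\circ)^k)$ has an irreducible component $P$ dominating $W^k$. The image of $P\times\mathbb P^1\to Z$ is constructible, irreducible and contained in $R$. Let $W'$ be its closure. ∎

**Lemma 3.2.** *There is a finite set $\Sigma\subset G$ whose hull contains a dense open subset of $G$.*

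*Proof.* Fix $u\in\mathcal B$. Its image $W_1$ lies in the hull of $\Sigma_1=\{u(t_0),\dots,u(t_k)\}$. Suppose $W_j\supset W_1$ is generically in $\langle\Sigma_j\rangle$ and $W_j\ne G$. Since ev is open, for general $y\in G\setminus W_j$ there is a balanced curve with values $y,u(t_1),\dots,u(t_k)$.

Put $\Sigma_{j+1}=\Sigma_j\cup\{y\}$. Lemma 3.1 gives an irreducible $W_{j+1}\supsetneq W_j$ generically in $\langle\Sigma_{j+1}\rangle$. The dimension increases at each step, so eventually $W_j=G$. ∎

Fix such a set $\Sigma$. Given $f:X\to G$ and a subspace $\Lambda\subset H^0(X,f^*T)$, there is a tautological lift
$$\tilde f:X\to Z,\qquad \tilde f(p)=\bigl(s\mapsto s(p)\bigr).$$

**Proposition 3.3.** *Suppose $\Sigma\subset f(X)$ and $\Lambda\cap f^*\mathfrak g=0$. Then $R=\langle\tilde f(X)\rangle$ contains a dense open subset of $Z$.*

*Proof.* **Step 1: the closure $W$ of $R$ is irreducible, full, generically in $R$, and dominates $G$.**

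Iterating the operation that defines the hull shows that $R$ is a countable union of constructible sets. The set $\pi(R)$ is full and contains $\Sigma$, so it contains a dense open subset of $G$. As $\mathbb C$ is uncountable, some irreducible closed $W$ which is generically in $R$ dominates $G$. Choose such a $W$ of maximal dimension.

Let $z\in R$. By $(*)$ and lifting, Lemma 3.1 applies to $W$ and $z$. Maximality gives $z\in W$. Thus $W=\overline R$.

Let $W^\circ\subset R$ be dense and open in $W$. By étaleness, $\mathrm{ev}^{-1}((W^\circ)^{k+1})$ is dense in $\mathrm{ev}^{-1}(W^{k+1})$. Curves in the first set lie in $R$, so curves in the second lie in $W$. Hence $W$ is full.

It remains to prove that $W=Z$.

**Step 2: the general fibre $W_x$ is an affine subspace of $Z_x$.**

Choose a dense open set $G^\circ\subset G$ over which the fibres of $W$ have pure dimension $w$ and a constant number $c\geq1$ of irreducible components. Let $x\in G^\circ$. Choose $u\in\mathcal B$ with $u(t_0)=x$ and all $u(t_i)\in G^\circ$. Choose a further point $t\in\mathbb A^1$ with $u(t)\in G^\circ$.

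Over $\mathbb A^1$, identify lifts of $u$ with $\mathbb C^n$-valued polynomials of degree at most $k$. Since $W$ is full, Lagrange interpolation gives
$$\sum_{i=0}^k\gamma_i\,W_{u(t_i)}\subset W_{u(t)},\qquad \gamma_i=\prod_{j\ne i}\frac{t-t_j}{t_i-t_j}\neq0 .$$
Put $A=\gamma_0W_x$ and $B=\gamma_1W_{u(t_1)}$. Then $A+B$ lies in a translate of $W_{u(t)}$.

Let $A_1$ and $B_1$ be irreducible components of $A$ and $B$. The closure of $A_1+B_1$ is irreducible of dimension at most $w$, so it equals $A_1+b$ for every $b\in B_1$. Hence $B_1-B_1$ lies in the group $U$ of translations preserving $A_1$. This algebraic subgroup of $\mathbb C^n$ is a linear subspace of dimension at most $w$. It follows that $\dim U=w$ and that $A_1$ and $B_1$ are cosets of $U$.

The components were arbitrary, so $A$ and $B$ are each a union of $c$ cosets of the same $U$. In the torsion-free group $\mathbb C^n/U$, a sum of two sets of size $c$ has at least $2c-1$ elements. Thus $2c-1\le c$, and $c=1$.

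**Step 3: the direction of $W_x$ is $\Lambda'\otimes T_x$ for a fixed subspace $\Lambda'\subset\Lambda^*$.**

After shrinking $G^\circ$, the directions of the $W_x$ form a subbundle over $G^\circ$. Extend it to a saturated subsheaf $\mathcal U\subset\Lambda^*\otimes T$ of rank $w$. If $w=0$, take $\Lambda'=0$. Assume $w>0$.

The sheaf $\mathcal U$ is a subbundle outside a set of codimension at least two. By Kleiman transversality, a general translate $u$ of a balanced curve avoids that set and has all $u(t_i)\in G^\circ$. Its lifts through points of the $W_{u(t_i)}$ lie in $W$, and form an affine space of dimension $(k+1)w$. Their differences are sections of $u^*\mathcal U$. Therefore
$$h^0(u^*\mathcal U)\ge(k+1)w .$$
Since $u^*\mathcal U\subset\mathcal O(k)^n$, this forces $u^*\mathcal U\cong\mathcal O(k)^w$.

As $\operatorname{Pic}G=\mathbb Z$, the sheaves $\mathcal U$ and $T$ have the same slope. A saturated subsheaf of a polystable bundle with the same slope is a direct summand [HL, §1.6]. Since $T$ is stable, $\mathcal U=\Lambda'\otimes T$ for some $\Lambda'$.

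**Step 4: $\Lambda'=\Lambda^*$.**

Otherwise, choose $0\neq s\in\Lambda$ annihilated by $\Lambda'$. For $x\in G^\circ$, the vector $z(s)\in T_x$ is independent of $z\in W_x$. This defines a vector field $v$ on $G^\circ$.

A balanced curve $u$ with all $u(t_i)\in G^\circ$ lifts to $W$, so $u^*v$ is regular on all of $\mathbb P^1$. Suppose $v$ had a non-zero polar divisor $\Delta$. As a section of $T(\Delta)$, it would be non-zero at the general point of each component of $\Delta$. A general translate of $u$ meets the ample divisor $\Delta$, and only at points where this section is non-zero. Then $u^*v$ would have a pole, which is impossible.

Hence $v\in H^0(G,T)=\mathfrak g$. The identity $z(s)=v(\pi z)$ now holds on all of $W$, by irreducibility. On $\tilde f(X)$ it says that $s=f^*v$, contrary to the hypothesis.

So $\Lambda'=\Lambda^*$, and $W=Z$. ∎

## 4. Proof of Theorem A

An **extension** of an admissible map $f:X\to G$ is a map obtained from it by finitely many of the following moves.

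* **(I)** Insert a contracted $\mathbb P^1$, as a tail at a smooth point or as a bridge at a node.
* **(II)** Given distinct smooth points $p_0,\dots,p_k$ and a balanced curve with $u(t_i)=f(p_i)$, attach it by gluing $t_i$ to $p_i$.

Neither move changes $H^0(f^*T)$ or $H^1(f^*T)$. For (II) this follows from (2), since $\mathcal O(k)(-\sum t_i)=\mathcal O(-1)$. So extensions are admissible, and the lift $\tilde f$ defined by a subspace $\Lambda$ extends canonically to them.

Move (I) preserves $(g,d)$, and move (II) adds $(k,rm)$ to it. Both preserve $\beta$.

**Lemma 4.1.** *Let $z_1,\dots,z_l\in\langle\tilde f(X)\rangle$, not necessarily distinct. Some extension has distinct smooth points $p_i$ with $\tilde f(p_i)=z_i$.*

*Proof.* By move (I), any point in the image of a lift can be made the image of infinitely many smooth points.

Let $R'$ be the set of $z$ such that every extension of $X$ has a further extension whose lift passes through $z$. It contains $\tilde f(X)$. Any finite list in $R'$ is realized by distinct smooth points, after successive extensions. Move (II) and the uniqueness of lifts then show that $R'$ is full. So $R'\supset\langle\tilde f(X)\rangle$. ∎

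**Lemma 4.2.** *An admissible map with $\Sigma\subset f(X)$ has an extension on which $H^0(E)=V$.*

*Proof.* Restriction of sections of $E$ is bijective under (I). It is injective under (II), since $m<k+1$. Replace $X$ by an extension minimizing $h^0(E)$. Every section of $E$ now extends to every further extension.

The bundle $E$ is simple. Indeed, an endomorphism is scalar on a component where $E$ is stable. After subtracting this scalar it vanishes everywhere, because $X$ is connected and endomorphisms of semistable bundles on smooth curves have constant rank.

Suppose $\sigma\in H^0(E)\setminus V$. For $\phi\in V^*$ put $s_\phi=\phi|_M\otimes\sigma\in H^0(f^*T)$. If $s_\phi$ is induced by $A\in\operatorname{End}V$, then $v\mapsto\phi(v)\sigma-Av$ defines a map $V\otimes\mathcal O\to E$ that kills $M$. It therefore induces a scalar endomorphism of $E$. So $\phi(v)\sigma\in V$ for all $v$, which gives $\phi=0$.

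Thus $\Lambda=\{s_\phi\}\cong V^*$ satisfies the hypotheses of Proposition 3.3. But the formula $s_\phi=\phi|_M\otimes\sigma$ persists on all extensions. By Lemma 4.1, every $z\in\langle\tilde f(X)\rangle$ over $x$ satisfies $z(s_\phi)=0$ whenever $\phi$ vanishes on $\mathcal S_x$. This is a proper closed condition on $Z$, contradicting Proposition 3.3. ∎

**Proposition 4.3.** *Let $f:X\to G$ be admissible of genus $g_1$ and degree $d_1$, with $\Sigma\subset f(X)$ and $H^0(E)=V$. Let $j$ be an integer with $0\le jrm\le\beta(g_1,d_1)$. For all large $a$ there is an admissible map with $H^0(E)=V$ and*
$$(g,d)=(g_1+j+ak,\ d_1+arm).$$

*Proof.* By (1), there is a subspace $\Lambda\subset H^0(f^*T)$ of dimension $jrm$ with $\Lambda\cap f^*\mathfrak g=0$. By Proposition 3.3, for general $x\in G$ the hull of $\tilde f(X)$ contains a dense open subset of $\operatorname{Hom}(\Lambda,T_x)$. Choose $z_1,z_1',\dots,z_j,z_j'$ in this subset so that
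$$(z_i-z_i')_{i=1}^j:\Lambda\to T_x^{\oplus j}$$
is an isomorphism.

By Lemma 4.1, some extension $X'$ has distinct smooth points $p_i,p_i'$ lifting to $z_i,z_i'$. The number $a$ of moves (II) used can be increased at will: the hull contains the values of a general balanced curve, so we can attach copies of that curve.

Glue $p_i$ to $p_i'$ for each $i$, obtaining a nodal curve $X''$. All these points map to $x$, so the map descends to $X''$. In the exact sequence
$$H^0(X',f^*T)\to T_x^{\oplus j}\to H^1(X'',f^*T)\to H^1(X',f^*T)=0,$$
the first arrow is $s\mapsto(s(p_i)-s(p_i'))_i$. It is surjective already on $\Lambda$. Hence the map on $X''$ is admissible, with the stated genus and degree. Neither extension nor gluing increases $h^0(E)$. ∎

**Proof of Theorem A(1).** We first build one starting curve for each residue class of degrees modulo $rm$.

Take an elliptic curve of degree $rm+1\ge k$ from Lemma 2.2. It is admissible, because its degree is prime to $r$ and $m$. At one point, attach a suitable translate of an elliptic curve of degree $e\geq k$ from the same lemma, choosing $e$ to give the required residue class.

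By $(*)$, any two points of $G$ are joined by a chain of two balanced curves. Attach such chains as tails until the image contains $\Sigma$. Attach further balanced tails until $\beta\ge krm$. By (2) the map remains admissible. Finally, apply Lemma 4.2.

We now have $rm$ maps satisfying the hypotheses of Proposition 4.3, each with $\beta(g_1,d_1)\ge krm$. Each allows only finitely many values of $j$. So there is a single $a_0$ such that Proposition 4.3 holds for all these maps, all allowed $j$, and all $a\ge a_0$.

Suppose $0\le\beta(g,d)<krm$. Take the starting curve with $d=d_1+arm$ for some $a\in\mathbb Z$, and put $j=g-g_1-ak$. Then
$$\beta(g,d)=\beta(g_1,d_1)-jrm ,$$
so $0\le jrm\le\beta(g_1,d_1)$. In particular $j$ is bounded, and $a=(g-g_1-j)/k\ge a_0$ once $g\ge g_0(r,k)$. Proposition 4.3 gives an admissible map of genus $g$ and degree $d$ with $H^0(E)=V$.

Attaching a balanced tail preserves $g$, raises $d$ by $rm$, and raises $\beta$ by $krm$. So admissible maps exist for every $d$ with $\beta\ge0$. Apply Lemma 2.1. ∎

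**Proof of Theorem A(2).** Specialize a general curve to the given one. After base change, Langton's theorem [HL, §2.B] gives a semistable limit of the bundle in (1). By semicontinuity, the limit has $h^0\ge k$. ∎

**Proof of Theorem A(3).** Write $d=d'+brm$ with $b\geq0$ and $0\le\beta(g,d')<krm$. The proof of (1) gives a good system $(E',V)$ of degree $d'$ with $V=H^0(E')$. Let $M$ be its kernel bundle.

The bundles $E\supset E'$ with $E/E'$ of length $brm$ form an irreducible family, parametrized by a Quot scheme of $E'^\vee$. This family contains the stable bundle $E'(bm\,p)$, so its general member is stable.

By hypothesis, $h^1(E')=k-d'+r(g-1)\ge brm$. A general positive elementary transformation of length one lowers a non-zero $h^1$ by one. Hence the general $E$ has $H^0(E)=V$. The kernel of its Petri map is
$$H^0(M\otimes E^\vee\otimes K)\subset H^0(M\otimes E'^\vee\otimes K)=0 .$$
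So $B(r,d,k)$ is smooth of dimension $\beta$ at $E$. ∎

## 5. Proof of Theorem B

**Proposition 5.1.** *Let $g-1=n_1+\dots+n_N$ with $n_1\ge\dots\ge n_N\ge1$, and put $n_0=n_1$. Let $d_0,\dots,d_N$ be integers with*
$$d_i\ge\max\{k,\ n_irm/k\},\qquad \gcd(d_0,rm)=1 .$$
*Then a general curve of genus $g$ carries a good system of type $(r,\sum d_i,k)$.*

*Proof.* Take elliptic curves $Y_i$ and maps $f_i:Y_i\to G$ of degree $d_i$ as in Lemma 2.2. The bundle $f_i^*T$ is semistable of slope at least $n_i$. So $H^1(f_i^*T(-D))=0$ for a general effective divisor $D$ of any degree between $1$ and $n_i$. When $f_i^*T(-D)$ has degree zero, this holds because it is an iterated extension of line bundles of degree zero, all non-trivial for general $D$.

Choose disjoint general divisors on $Y_i$: a divisor $D_i^-$ of degree $n_i$ for $i\ge1$, and a divisor $D_i^+$ of degree $n_{i+1}$ for $i<N$. Let $\mathcal M_i\subset\operatorname{Mor}(Y_i,G)$ be an irreducible open neighbourhood of $f_i$ on which semistability and these vanishings persist. The evaluation maps at $D_i^\pm$,
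$$\mathrm{ev}_i^-:\mathcal M_i\to G^{n_i},\qquad\mathrm{ev}_i^+:\mathcal M_i\to G^{n_{i+1}},$$
are smooth, so they are open and dominant.

By descending induction, shrink the $\mathcal M_i$ so that $\mathrm{ev}^+_{i-1}(\mathcal M_{i-1})\subset\mathrm{ev}^-_i(\mathcal M_i)$. We can then choose maps successively so that they glue when $D_{i-1}^+$ is identified with $D_i^-$.

The resulting curve has genus $1+\sum_{i\geq1} n_i=g$. The map is admissible by (2), since $E$ and $M$ are stable on $Y_0$. Apply Lemma 2.1. ∎

**Proof of Theorem B(1).** The hypothesis says that $d\ge k+rm+rm(g-1)/k$. Write $g-1=ak+b$ with $1\le b\le k$. Take $n_1=\dots=n_a=k$ and $n_{a+1}=b$. Take $d_0=rm+1$ and $d_1=\dots=d_a=rm$, noting that $rm\ge k$. The remaining degree is
$$d_{a+1}=d-(a+1)rm-1\ \ge\ k-1+brm/k .$$
This integer is at least $\max\{k,brm/k\}$, so Proposition 5.1 applies. ∎

**Proof of Theorem B(2).** Since $g-1\ge q(q-1)$, we can write $g-1=\sum_{i\geq1} n_i$ with $n_i\in\{q,q+1\}$. With $k=r\lambda$, we have $rm/k=r(1-1/\lambda)$ and $qrm/k\ge k$.

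Take $d_i=\lceil n_irm/k\rceil$ for $i\ge1$. Let $d_0$ be the least prime exceeding $(q+1)rm/k$. It exceeds $k$, so it is prime to $rm$. By the prime number theorem, as $r\to\infty$,
$$\frac1r\sum d_i\ \longrightarrow\ \Bigl(1-\frac1\lambda\Bigr)(g+q)\ <\ \mu_{BN}(\lambda)+2\ \le\ \mu .$$
For large $r$, increase $d_1$ until $\sum d_i=r\mu$, and apply Proposition 5.1. ∎

## 6. Proof of Theorem C

Write $M_F$ for the kernel bundle of $(F,H^0(F))$. We use classical Brill–Noether theory, including the Gieseker–Petri theorem [ACGH]. We also use the rank one case of Butler's conjecture: on a general curve of genus $g\geq3$, a general linear series with at least three sections is base point free and has stable kernel bundle ([FL, Theorem 1.3]; see also [BN, §2]).

### Genus four

Let $A$ and $A'=K\otimes A^{-1}$ be the two pencils of degree $3$. Let $(E,V)\in S_0(3,11,6)$. The bundle $E\otimes A$ is semistable of slope $20/3>2g-2$, so $h^0(E\otimes A)=11$. The map
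$$V\otimes H^0(A)\to H^0(E\otimes A)$$
has a $12$-dimensional source. Hence $H^0(M\otimes A)\ne0$, that is, $A^{-1}\subset M$. Since $-3>-11/3=\mu(M)$, the bundle $M$ is not semistable.

It remains to show that $S_0(3,11,6)\neq\emptyset$. Let $L$ be a general line bundle of degree $7$. Then $E=K\otimes M_L$ is stable of rank $3$ and degree $11$, and
$$h^0(E)\ge h^0(L)h^0(K)-h^0(K\otimes L)=16-10=6.$$

Let $p\in C$. The bundle $K(-p)$ is base point free. A section of $A'(-p)$ gives an inclusion $H^0(A)\subset H^0(K(-p))$, and hence an exact sequence of bundles
$$0\to A^{-1}\to M_{K(-p)}\to A'^{-1}(p)\to0 .$$
Both $H^0(E(-p))$ and $H^0(M_{K(-p)}\otimes L)$ are the kernel of multiplication on $H^0(L)\otimes H^0(K(-p))$. Since $L$ is general, $h^0(L\otimes A^{-1})=h^0(L\otimes A'^{-1})=1$. Therefore $h^0(E(-p))\le1+2=3$ for every $p$.

It follows that $h^0(E)=6$ and that $E$ is globally generated. This proves (1).

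### Genus $g=ab$ with $a\geq3$, $b\geq2$

**Two line bundles.** Note that $\ell=g-1+a-b$. Choose a line bundle $L$ of degree $\ell$ with $h^0(L)=a$ and $h^1(L)=b$. Its Brill–Noether number is $0$. The variety $G^{a-1}_{\ell+1}$ of linear series is irreducible of dimension $a$. Let $L'$ be a general member; it is complete, with $h^1(L')=b-1$.

Both series are base point free. The bundles $P=M_L^\vee$ and $P'=M_{L'}^\vee$ are stable of rank $a-1$, with degrees $\ell$ and $\ell+1$. We claim that
$$H^1(P\otimes L)=H^1(P'\otimes L)=0. \tag{3}$$
The first vanishing is injectivity of the Petri map of $L$. The second is injectivity of multiplication on $H^0(L')\otimes H^0(K\otimes L^{-1})$. By the first, this holds at the point $(L(p),H^0(L))$ of $G^{a-1}_{\ell+1}$, so it holds at the general point.

By (3), $h^0(P\otimes L)=a^2-1$. Since $P$ is simple, the sequence
$$0\to P\otimes P^\vee\to P\otimes H^0(L)\to P\otimes L\to0$$
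gives $a\,h^0(P)\le a^2$. Hence
$$H^0(P)=H^0(L)^*. \tag{4}$$

**An extension.** The coboundary map $\operatorname{Ext}^1(L,L')\to\operatorname{Hom}(H^0(L),H^1(L'))$ has source of dimension at least $g-2$ and target of dimension $g-a<g-2$. So there is a non-split extension
$$0\to L'\to F\to L\to0$$
in which all sections of $L$ lift. The bundle $F$ is generated, with $h^0(F)=2a$ and $H^0(F^\vee)=0$.

Put $E=M_F^\vee$ and $V=H^0(F)^*$. This is a generated system of type $(2a-2,2\ell+1,2a)$, and there is an exact sequence
$$0\to P\to E\to P'\to0. \tag{5}$$
This sequence does not split. Indeed, by (4), a splitting $M_L\to M_F$ would be the restriction of a linear section $H^0(L)\to H^0(F)$. That section would descend to a splitting $L\to F$.

**Stability of $E$.** Put $\theta(S)=\deg S-(b+1)\operatorname{rk}S\in\mathbb Z$. Then $\theta(P)=0$ and $\theta(P')=\theta(E)=1$. By stability, non-zero proper subsheaves of $P$ have $\theta<0$, and proper subsheaves of $P'$ have $\theta\le0$.

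A non-zero subsheaf $S\subset E$ with $\mu(S)\ge\mu(E)$ has $\theta(S)\ge1$. It must therefore surject onto $P'$ and meet $P$ in $0$ or $P$. Since (5) does not split, $S=E$. Thus $E$ is stable.

**Instability on an open set.** Let $\Omega\subset S_0(2a-2,2\ell+1,2a)$ be the open set of systems $(E_1,V_1)$ with $H^1(E_1\otimes L)=0$. By (3) and (5), it contains $(E,V)$. For every member of $\Omega$,
$$h^0(E_1\otimes L)=2\ell+1+(2a-2)(a-b)=2a^2-1<\dim\bigl(V_1\otimes H^0(L)\bigr).$$
So its kernel bundle contains $L^{-1}$, which has degree $-\ell$. The kernel bundle has slope $-\ell-\tfrac12$, so it is not semistable. This proves (2).

Every composite $g>4$ can be written as $ab$ with $a\ge3$ and $b\ge2$, so Theorem C follows. ∎

For $a=3$ the type is $(4,4b+5,6)$, with $g=3b$ and $\beta=3$. For large $b$, Theorems A and C show that this one moduli space has a component on which Butler's conjecture holds and another on which it fails.
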